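\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathsf D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Traces and the Weyl--Berry conjecture]{Traces of resolvent power differences and the
Weyl--Berry conjecture for planar domains with fractal boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
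Let $\Omega\subset\R^2$ be a bounded open set whose complement has finitely many components,
and let $1<d<2$. It is shown that the Dirichlet counting function of $\Omega$ falls short of
its Weyl term by an amount comparable to $\lambda^{d/2}$, for all large $\lambda$, if and only if
the inner $r$-neighbourhood of $\partial\Omega$ has area comparable to $r^{2-d}$. This proves the
two-sided form of the Weyl--Berry conjecture for all finitely connected planar domains.
Both conditions are also equivalent to a two-sided bound for traces of resolvent power differences.
For the Koch snowflake the second term is $-g(\log\lambda)\lambda^{d/2}$, away from at most
countably many jumps of $g$, where $g$ is periodic and bounded away from zero.
The main tool is a weighted P\'olya inequality.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^2$ be a bounded open set, let $A_\Omega$ be the self-adjoint Dirichlet
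Laplacian in $L^2(\Omega)$, and let $N_\Omega(\lambda)$ be the number of its eigenvalues below
$\lambda$. We study the remainder in Weyl's law,
\[
  \xi_\Omega(\lambda):=\frac{|\Omega|}{4\pi}\lambda-N_\Omega(\lambda).
\]
Put $\delta(x):=\dist(x,\partial\Omega)$ and $\Omega_r:=\{x\in\Omega:\delta(x)<r\}$.
The boundary has inner Minkowski dimension $d$, with positive lower and finite upper content, if
\begin{equation}\label{mink}
  |\Omega_r|\asymp r^{2-d},\qquad r\to0.
\end{equation}
Here $f\asymp g$ means that $f/g$ eventually lies between two positive constants.

On a smooth domain in $\R^n$ the spectral effect of a boundary condition is that of an object of
dimension $n-1$. M.\,Sh.~Birman \cite{B62} saw this in the singular values of resolvent differences.
J.~Behrndt, M.~Langer and V.~Lotoreichik \cite{BLL13} treated higher powers of the resolvents and
non-local Robin conditions, and expressed the traces of the differences through operators on
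the boundary. Such traces are averages of a spectral shift function. For an arbitrary $\Omega$ one
can compare $A_\Omega$ with the Laplacian in $\R^2$ by means of
\[
  R_m(t):=\mathbf 1_\Omega(-\Delta+t)^{-m}\mathbf 1_\Omega-(A_\Omega+t)^{-m},\qquad t>0,\ m\ge2.
\]
Both terms are of trace class, and the shift function is $\xi_\Omega$:
\begin{equation}\label{trace}
  \tr R_m(t)=m\int_0^\infty\frac{\xi_\Omega(\lambda)}{(\lambda+t)^{m+1}}\,d\lambda.
\end{equation}
The underlying question is whether the dimension of the boundary governs the shift function
itself, and not only its averages, and whether this persists when the dimension is not an integer.

M.\,V.~Berry \cite{Be79} conjectured that it does. Brossard and Carmona \cite{BC86} showed that
his Hausdorff dimension has to be replaced by the Minkowski dimension. They obtained two-sided
bounds for the heat trace; see also \cite{vdB94}. For $1<d<2$ the upper bound
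$\xi_\Omega(\lambda)=O(\lambda^{d/2})$ under \eqref{mink} is due to Lapidus and Fleckinger-Pell\'e
\cite{LF88,L91}. An asymptotic formula with a coefficient determined by the Minkowski content is
true on the line \cite{LP93} and false in higher dimensions \cite{LP96}. What remains is the
two-sided form of the conjecture, cf.\ \cite{L91,L93}: condition \eqref{mink} should imply
\begin{equation}\label{WB}
  \xi_\Omega(\lambda)\asymp\lambda^{d/2},\qquad\lambda\to\infty.
\end{equation}
Some restriction on $\Omega$ is needed, since deleting a countable closed set can change $d$
without changing the spectrum. On the line the analogues of \eqref{mink} and \eqref{WB} are
equivalent \cite{LP93}. In the plane the lower bound in \eqref{WB} has, to our knowledge, been
proved only for specially constructed sets, as in \cite{FV93,LV96,MV97}, and not for the Koch
snowflake. Even the sign of $\xi_\Omega$ is a matter of P\'olya's conjecture. Very recently Tang and
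Wang \cite{TW26} established that conjecture for the Dirichlet Laplacian on simply connected planar
domains, which gives $\xi_\Omega>0$ there.

The main result of this paper is Theorem~\ref{thm:main}. If $\R^2\setminus\Omega$ has finitely many
components and $1<d<2$, then
\begin{equation}\label{equiv}
  |\Omega_r|\asymp r^{2-d}\quad\Longleftrightarrow\quad
  \tr R_m(t)\asymp t^{d/2-m}\quad\Longleftrightarrow\quad
  \xi_\Omega(\lambda)\asymp\lambda^{d/2}.
\end{equation}
No self-similarity and no further regularity is assumed. The first equivalence is in essence
contained in \cite{BC86,vdB94}. The new part is the lower bound for $\xi_\Omega(\lambda)$ at
every large $\lambda$. For simply connected domains it improves P\'olya's inequality by a second
term of the exact order,
\[
  N_\Omega(\lambda)\le\frac{|\Omega|}{4\pi}\lambda-c\lambda^{d/2},\qquad\lambda\ge1.
\]
For the Koch snowflake we obtain in Theorem~\ref{thm:koch} a two-term formula with a positive
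periodic coefficient, of the type conjectured in \cite{L93}. We do not decide whether this
coefficient is continuous or non-constant. Neumann conditions on the fractal boundary and
dimensions $n\ge3$ are not treated.

The proof rests on a weighted P\'olya inequality (Proposition~\ref{prop:polya}), in which area can
be traded against a multiple of $|Lu|^2$, where $Lu$ is close to $2\partial u$ near the boundary.
If $d>1$, half of a thin boundary layer is so well shielded that eigenfunctions have very small
gradients there, and its area can be discounted at a lower cost than it saves. For the weight zero,
Proposition~\ref{prop:polya} is the non-strict form of the theorem of \cite{TW26}. We claim no
priority for that case, nor for the arguments of Section~\ref{sec:abs} in so far as they overlap
with that work. These arguments use the classical theory of dissipative Volterra operators
\cite{GK70} and the rank-one self-commutator of the shift, in the spirit of \cite{HH73}.

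The remaining sections are arranged as follows. In Section~\ref{sec:abs} an index bound for Volterra
operators is applied to unitary connections, and the weighted P\'olya inequality is derived.
Section~\ref{ssec:layer} contains the estimates in the boundary layer. The main results are
stated and proved in Section~\ref{ssec:main}.

\section{Volterra operators and a weighted P\'olya inequality}\label{sec:abs}

In this section no fractal geometry appears. Inner products are linear in the first entry, and
$\partial:=\frac12(\partial_1-i\partial_2)$.

\subsection{Volterra operators and connections}

We begin with an abstract bound for the number of negative directions of a triangular operator.

\begin{lem}\label{lem:volterra}
Let $V$ be a bounded operator in a Hilbert space such that $\re V$ is non-negative and of trace class.
Assume that for each $\gamma\in(0,1)$ there are orthogonal projections with $E_1+\dots+E_J=I$,
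$E_iVE_j=0$ for $i>j$, and $\|E_jVE_j\|\le\gamma$. If $((I+iV)g,g)$ is real and negative for all
$g\ne0$ in a finite-dimensional subspace $\cF$, then $\pi\dim\cF\le\tr\re V$.
\end{lem}

\begin{proof}
For a matrix $T$ with $\im T>0$ let $\Theta(T)$ be the sum of the arguments, taken in $(0,\pi)$, of its
eigenvalues. Let $T_1$ be the compression of $T$ to a subspace and $T_2$ its Schur complement.
Both have positive imaginary part, and $\det T=\det T_1\det T_2$. Hence
$\Theta(T)-\Theta(T_1)-\Theta(T_2)$ is a continuous function with values in $2\pi\mathbb Z$ on the
convex set $\{\im T>0\}$. It vanishes at $T=iI$, so $\Theta(T_1)\le\Theta(T)$.

Apply this to the compression $T$ of $I+iV+i\eps$ to $\bigoplus_jE_j\cF$ and to the subspace $\cF$, and
let $\eps\downarrow0$. Then $\Theta(T_1)\to\pi\dim\cF$. The compression of $V$ is block triangular, so its
eigenvalues $\nu$ satisfy $|\nu|\le\gamma$ and $\re\nu\ge0$. Therefore
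\[
  \pi\dim\cF\le\sum_\nu\arg(1+i\nu)\le\sum_\nu\frac{\re\nu}{1-\gamma}\le\frac{\tr\re V}{1-\gamma},
\]
and $\gamma$ is arbitrary.
\end{proof}

Let $G\subset\R^2$ be a simply connected domain, $\cK$ a Hilbert space, $e_0\in\cK$ a unit vector and
$P_0:=(\cdot,e_0)e_0$. Consider a connection $\D_j=\partial_j+a_j$, $j=1,2$, where the $a_j$ are smooth
functions on $G$ with bounded skew-adjoint values. We assume that
\[
  [\D_1,\D_2]=ibP_0\qquad\text{with a function }b>0.
\]
A one-form $\eta=\eta_1dx_1+\eta_2dx_2$ with $\eta_j\in C_0^\infty(G;\cK)$ is called \emph{admissible} if
$\D_1\eta_2-\D_2\eta_1=\phi\,e_0$ for a scalar function $\phi$. For such $\eta$ we set
\[
  Q[\eta]:=\int_G\Bigl(b^{-1}|\phi|^2-2\im(\eta_1,\eta_2)\Bigr)dx.
\]
These notions are invariant under orientation preserving diffeomorphisms if $b$ and $\phi$ are
transformed as coefficients of two-forms.

\begin{prop}\label{prop:conn}
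Every space of admissible forms on which $Q$ is negative definite has dimension at most
$\frac1{2\pi}\int_Gb\,dx$.
\end{prop}

\begin{proof}
It suffices to consider a finite-dimensional space. Map $G$ diffeomorphically onto a square and
pass to a smaller square containing all supports. Thus we may assume that $G=(0,1)^2$ and that
the data are smooth on $\overline G$. Parallel transport along the edge $x_1=1$, and then along
horizontal lines, yields a unitary gauge in which $a_1=0$ and $a_2(1,\cdot)=0$. In this gauge $e_0$
becomes a field $v(x)$ of unit vectors. For admissible $\eta$ put
\[
  \psi(x):=\int_0^{x_1}\eta_1(s,x_2)\,ds,\qquad \Psi(t):=\psi(1,t),\qquad
  \psi_v:=(\psi,v),\qquad \tilde\phi:=\phi-ib\psi_v.
\]
Then $\psi$ vanishes near the three other edges and $\partial_1(\eta_2-\D_2\psi)=\tilde\phi v$. Hence
\begin{equation}\label{Psi}
  \Psi'(t)=-\int_0^1(\tilde\phi v)(x_1,t)\,dx_1,\qquad\Psi(0)=0.
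\end{equation}
Integration by parts and $\D_1\psi=\eta_1$ give
\begin{align*}
  \int_G\phi\,\overline{\psi_v}&=\int_G(\eta_1,\D_2\psi)-\int_G(\eta_2,\eta_1),\\
  2\im\int_G(\eta_1,\D_2\psi)&=\int_Gb|\psi_v|^2+i\int_0^1(\Psi',\Psi)\,dt.
\end{align*}
Since $b^{-1}|\tilde\phi|^2=b^{-1}|\phi|^2+b|\psi_v|^2-2\im(\phi\overline{\psi_v})$, it follows that
\[
  Q[\eta]=\int_Gb^{-1}|\tilde\phi|^2+i\int_0^1(\Psi',\Psi)\,dt=((I+iV)g,g),\qquad g:=b^{-1/2}\tilde\phi.
\]
Here, by \eqref{Psi}, $V$ is the operator in $L^2(G)$ given by
\[
  (Vg)(y)=\int_{\{x_2>y_2\}}\sqrt{b(x)b(y)}\,\bigl(v(x),v(y)\bigr)\,g(x)\,dx.
\]
We have $2\re(Vg,g)=\|\int_Gb^{1/2}gv\,dx\|^2$, so $\re V\ge0$ and $\tr\re V=\frac12\int_Gb$. The kernel of
$V$ is bounded, so the projections onto thin horizontal strips have the properties required in
Lemma~\ref{lem:volterra}. The map $\eta\mapsto g$ is linear, and it is injective on a space where $Q$ is
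negative definite. Now the lemma yields the assertion.
\end{proof}

\subsection{A weighted P\'olya inequality}

By a \emph{smooth set} we mean a finite union $G$ of bounded simply connected $C^\infty$-domains with
disjoint closures. We write $\rho$ for the distance to $\partial G$, put $G_r:=\{x\in G:\rho<r\}$, and set
\[
  q[u]:=\|\nabla u\|^2-\|u\|^2=4\|\partial u\|^2-\|u\|^2,\qquad u\in H^1_0(G).
\]
Ancona's form of Hardy's inequality \cite{A86} states that
\begin{equation}\label{hardy}
  \|u/\rho\|\le4\|\nabla u\|,\qquad u\in H_0^1(G).
\end{equation}
Let $s$ be the arc length on the positively oriented boundary. The normal coordinates $(s,\rho)$,
$0<\rho<c(s)$, where $c$ is the continuous distance to the cut locus, map diffeomorphically onto an
open set $U\subset G$ of full measure; see, e.g.\ \cite{LN05}. The Jacobian $J$ is positive and affine
in $\rho$, and equals $1$ at $\rho=0$.

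Let $S$ be the unilateral shift in $\cK=\ell^2(\mathbb N_0)$, let $e_0$ be the first basis vector, and
choose
\[
  a_1:=\frac{S-S^*}{2},\qquad a_2:=\frac{S+S^*}{2i}.
\]
Then $[\D_1,\D_2]=\frac i2P_0$ and $(a_1-ia_2)e_0=-S^*e_0=0$. Hence for $u\in C_0^\infty(G)$ the form
$\eta:=ue_0(dx_1-i\,dx_2)$ is admissible, with $\phi=-2i\partial u$ and $\im(\eta_1,\eta_2)=|u|^2$.
Define $\psi_u$ on $U$ by integrating $\eta$ along the normals, that is, $\D_\rho\psi_u=\eta_\rho$ and
$\psi_u=0$ at $\rho=0$, and put
\[
  Lu:=2\partial u+\tfrac12(\psi_u,e_0).
\]
Parallel transport is unitary, so $|\psi_u(s,\rho)|\le\int_0^\rho|u(s,t)|\,dt$. As
$J(s,t)\ge\frac t\rho J(s,\rho)$ for $t\le\rho$, the Cauchy--Schwarz inequality gives
$J|\psi_u|^2\le\frac{\rho^3}2\int_0^\rho t^{-2}|u|^2J\,dt$. Therefore
\begin{equation}\label{psi}
  \int_{G_r}|\psi_u|^2\le r^4\int_{G_r}\rho^{-2}|u|^2,\qquad r>0.
\end{equation}
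In particular, $L$ extends to a bounded operator from $H_0^1(G)$ to $L^2(G)$, and \eqref{psi} remains valid.

\begin{prop}\label{prop:polya}
Let $G$ be a smooth set and let $\omega\colon G\to[-\frac12,\frac12]$ be measurable. If the form
$q[u]-\int_G\omega|Lu|^2$ is negative definite on a subspace $\cU\subset H_0^1(G)$, then
\[
  \dim\cU\le\frac1{4\pi}\int_G\frac{dx}{1-\omega}.
\]
\end{prop}

\begin{proof}
The form is an orthogonal sum over the components, so let $G$ be connected. Negative definiteness on
a finite-dimensional space is stable under approximation. We may therefore assume that
$\cU\subset C_0^\infty(G)$ and $\omega\in C_0^\infty(U)$. Put $h:=\omega/(1-\omega)$, and let $\alpha$ be the
solution of the ordinary differential equation
\[
  [\D_\rho,\alpha]=-\tfrac i2hJP_0,\qquad\alpha=0\ \text{ for $\rho$ near }c(s).
\]
It is skew-adjoint, and it is supported on the normal segments that join $\supp h$ to the boundary.
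Thus $\D':=\D+\alpha\,ds$ is a smooth connection on $G$. Since
$[\D_s+\alpha,\D_\rho]=\frac i2(1+h)JP_0$, it has $b=\frac12(1+h)$.

For $u\in\cU$ let $\eta$, $\phi$ and $\psi=\psi_u$ be as above, put $\beta:=\frac i2(\psi,e_0)$, and consider
the compactly supported form $\eta':=\eta+\alpha\psi\,ds$. From $\D_\rho\psi=\eta_\rho$ we obtain
\[
  \D'_s\eta'_\rho-\D_\rho\eta'_s=\D_s\eta_\rho-\D_\rho\eta_s-[\D_\rho,\alpha]\psi=J(\phi+h\beta)e_0,
\]
so $\eta'$ is admissible for $\D'$. Integrating the identity
\[
  \partial_\rho(\alpha\psi,\psi)=([\D_\rho,\alpha]\psi,\psi)+2i\im(\alpha\psi,\eta_\rho)
\]
along the normals we find $\im\iint(\alpha\psi,\eta_\rho)\,ds\,d\rho=\int_Gh|\beta|^2dx$. Hence the form
$Q'$ associated with $\D'$ satisfies
\[
  \tfrac12Q'[\eta']=\int_G\Bigl(\frac{|\phi+h\beta|^2}{1+h}-h|\beta|^2-|u|^2\Bigr)
  =\int_G\Bigl(|\phi|^2-|u|^2-\frac h{1+h}|\phi-\beta|^2\Bigr).
\]
The right-hand side equals $q[u]-\int_G\omega|Lu|^2$, because $\phi-\beta=-iLu$. The assertion now follows
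from Proposition~\ref{prop:conn} and $1+h=(1-\omega)^{-1}$.
\end{proof}

\section{The Dirichlet Laplacian on planar sets with fractal boundary}

In order to apply Proposition~\ref{prop:polya} we need a weight whose negative part has the larger
integral and whose positive part has the larger effect on eigenfunctions. It is built from the
estimates of the first subsection.

\subsection{Estimates in the boundary layer}\label{ssec:layer}

In this subsection $c$ and $C$ are absolute positive constants. The first lemma is standard. We write
$\cG(x,y)$ for the Green function and $p_s(x,y)$ for the heat kernel of $A_\Omega$, and put
$\ell_s(x):=(4\pi s)^{-1}-p_s(x,x)$.

\begin{lem}\label{lem:brown}
Let $\Omega$ be a bounded open set. Then $0\le\ell_s(x)\le Cs^{-1}e^{-\delta(x)^2/8s}$. If all components of
$\Omega$ are simply connected, then the following statements hold in addition.
\begin{itemize}
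\item[\rm(i)] $\ell_s(x)\ge cs^{-1}$ whenever $\delta(x)\le s^{1/2}$.
\item[\rm(ii)] $\int_{\Omega_r}\cG(x,y)\,dx\le Cr^2$ for all $y\in\Omega$ and $r>0$.
\end{itemize}
\end{lem}

\begin{proof}
Let $W$ be Brownian motion with generator $\Delta$, let $T$ be its exit time from $\Omega$, and let $p^0$ be
the free heat kernel. Then $\ell_s(x)=\mathbb E_x[p^0_{s-T}(W_T,x);T<s]$, which gives the first claim.
Let $\delta(x)\le r$. With a probability $c>0$, independent of $r$ by scaling, the path from $x$ stays in
$B(x,3r)$ up to time $r^2/2$ and closes a loop around $\overline{B(x,r)}$. This loop surrounds a point of
$\partial\Omega$, so simple connectivity forces $T\le r^2/2$. This implies (i). By the strong Markov property,
the supremum $\Theta$ over all starting points of the expected time spent in $\Omega_r$ before $T$ satisfies
$\Theta\le r^2+(1-c)\Theta$. This is (ii).
\end{proof}

For the rest of the subsection $G$ is a smooth set, and
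\[
  \cE_r(u):=\int_{G_r}\bigl(|\nabla u|^2+\rho^{-2}|u|^2\bigr).
\]
The next lemma shows that $Lu$ controls the full gradient near the boundary. It is a variant of
H\"ormander's weighted estimate \cite{H65}.

\begin{lem}\label{lem:carl}
For every $M>0$ there are $C_M,\eps_M>0$, depending only on $M$, with the following property. For
$0<\eps\le\eps_M$ there is a weight $w$ on $G$ such that $0<w\le\min\{1,C_M(\eps/\rho)^M\}$ and
\[
  \cE_\eps(u)\le C_M\int_Gw|Lu|^2+C_M\eps^M\cE_1(u),\qquad u\in H_0^1(G).
\]
\end{lem}

\begin{proof}
Fix a smooth function $F$ with $F=0$ on $(-\infty,0]$, $0\le F''\le\frac1{16}$, and $F'=M$ near $+\infty$. Put
$\varphi:=-F(\log(\rho/\eps))$ and $w:=e^\varphi$. This weight has the stated bound, decreases with $\rho$,
and equals $1$ on $G_\eps$. The function $-\log\rho=\sup_{p\notin G}(-\log|\cdot-p|)$ is subharmonic in $G$.
Hence
\[
  \Delta\varphi\ge-\tfrac1{16}\rho^{-2},\qquad|\nabla\varphi|\le M\rho^{-1}.
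\]
Let $v\in C_0^\infty(G)$, $y:=w^{1/2}v$ and $\nabla^\varphi:=\nabla+\frac i2(\partial_2\varphi,-\partial_1\varphi)$.
Integration by parts, justified by mollifying $-\log\rho$ on $\supp v$, gives
\[
  4\int w|\partial v|^2=\|\nabla^\varphi y\|^2+\frac12\int\Delta\varphi\,|y|^2
  \ge\|\nabla^\varphi y\|^2-\frac1{32}\|y/\rho\|^2.
\]
By the diamagnetic inequality and \eqref{hardy} we have $\|y/\rho\|^2\le16\|\nabla^\varphi y\|^2$.
Moreover, $w^{1/2}|\nabla v|\le|\nabla^\varphi y|+M|y|/\rho$. It follows that
\begin{equation}\label{carl}
  \int w\bigl(|\nabla v|^2+\rho^{-2}|v|^2\bigr)\le C_M\int w|\partial v|^2,\qquad v\in H_0^1(G).
\end{equation}

Let $\eps\le r\le\frac12$. Apply \eqref{carl} to $v=\chi u$, where $\chi=1$ on $G_r$, $\chi=0$ outside $G_{2r}$ and
$|\nabla\chi|\le1/r$. For $Y:=\int_{G_r}w(|\nabla u|^2+\rho^{-2}|u|^2)$ we obtain
\[
  Y\le C_M\int_{G_r}w|Lu|^2+C_M\int_{G_r}w|\psi_u|^2+C_M(\eps/r)^M\cE_1(u).
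\]
The function $w\mathbf 1_{G_r}$ is a superposition of the functions $\mathbf 1_{G_{r'}}$ with $r'\le r$. Thus
\eqref{psi} yields $\int_{G_r}w|\psi_u|^2\le r^4Y$. Fix $r=\eps_M$ so small that this term can be absorbed, and
note that $\cE_\eps(u)\le Y$.
\end{proof}

For $u\in\dom A_G$ we write $f:=(\Delta+1)u$. If $\theta$ is a real Lipschitz function, then
\begin{equation}\label{cacc}
  \|\nabla(\theta u)\|^2=\int|\nabla\theta|^2|u|^2+\re\int\theta^2(u-f)\overline u.
\end{equation}
For $0<\eps\le1$ fix a smooth $\zeta$ with $0\le\zeta\le1$, $\zeta=1$ on $G_{\eps/2}$, $\zeta=0$ on $G\setminus G_\eps$
and $\eps|\nabla\zeta|+\eps^2|\Delta\zeta|\le C$. Then
\begin{equation}\label{cut}
  \|\Delta(\zeta u)\|^2+\|(\Delta+1)((1-\zeta)u)\|^2\le C\bigl(\eps^{-2}\cE_\eps(u)+\|f\|^2\bigr).
\end{equation}

The term $\cE_1(u)$ in Lemma~\ref{lem:carl} cannot be dropped for all $u$. It can be absorbed after a
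small number of linear conditions has been imposed.

\begin{lem}\label{lem:obs}
Let $0<\eps\le1$ and $R\ge2$. There is a subspace of $\dom A_G$ of codimension at most
$C\sum_{j\ge0}|G_{2^jR}|/(2^jR)$ on which
\[
  \cE_1(u)\le CR^6\bigl(\eps^{-2}\cE_\eps(u)+\|f\|^2\bigr).
\]
\end{lem}

\begin{proof}
Let $J_0$ and $Y_0$ be the Bessel functions of order zero. For $r\ge1$ put
\[
  Z_r:=\int_{|x|<r}J_0(|x|)^2dx\ge cr,\qquad k_r(x):=Z_r^{-1}J_0(|x|)\mathbf 1_{\{|x|<r\}}.
\]
Then $\|k_r\|_{L^2}^2\le C/r$ and $\|k_r\|_{L^1}\le Cr^{1/2}$. By the mean value formula, $(k_r*h)(x)=h(x)$
whenever $(\Delta+1)h=0$ near $\overline{B(x,r)}$. Let $\Phi:=\frac14Y_0(|\cdot|)$, which is a fundamental
solution of $\Delta+1$. Then $\Phi_r:=\Phi-k_r*\Phi$ vanishes for $|x|>r$, and hence $\|\Phi_r\|_{L^1}\le Cr^3$.

Extend $v:=(1-\zeta)u$ by zero and put $g:=(\Delta+1)v$. We have $v=\Phi_r*g+k_r*v$. On $G_r$ the last term
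equals $K_rv$, where $K_rv:=\mathbf 1_{G_r}\bigl(k_r*(\mathbf 1_{G_{2r}}v)\bigr)$. The squared Hilbert--Schmidt
norm of $K_r$ is at most $C|G_r|/r$. Therefore at most $C|G_r|/r$ of its singular values exceed $\frac1{16}$.
Under that many linear conditions on $u$,
\[
  \|v\|_{L^2(G_r)}\le Cr^3\|g\|+\tfrac1{16}\|v\|_{L^2(G_{2r})}.
\]
Impose these conditions for all $r=2^jR$ and iterate. This gives $\|v\|_{L^2(G_R)}\le CR^3\|g\|$, and so
\[
  \|u\|_{L^2(G_2)}\le CR^3\|g\|+\cE_\eps(u)^{1/2}.
\]
Finally, \eqref{cacc} and \eqref{hardy}, with $\theta=1$ on $G_1$ and $\theta=0$ outside $G_2$, yield
$\cE_1(u)\le C(\|u\|^2_{L^2(G_2)}+\|f\|^2)$. It remains to estimate $g$ by \eqref{cut}.
\end{proof}

The last lemma produces the shielded set. The larger the thin layer $G_t$, the less harmonic measure
a typical part of it receives.

\begin{lem}\label{lem:shield}
Let $0<4t\le\eps\le1$. There is a measurable set $X\subset G_t$ such that $|X|\ge\frac12|G_t|$ and
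\[
  \int_X|Lu|^2\le C\,\frac{t^2|G_\eps|}{\eps^2|G_t|}\bigl(\cE_\eps(u)+\|f\|^2\bigr),\qquad u\in\dom A_G.
\]
\end{lem}

\begin{proof}
Let $\cG$ be the Green function of $G$. Put $p(x):=\int_{G_\eps}\cG(x,y)\,dy$, extended by zero, and
$\bar p(x):=t^{-2}\int_{B(x,2t)}p$. By Lemma~\ref{lem:brown}\,(ii),
\[
  \int_{G_t}\bar p\le4\pi\int_{G_{3t}}p\le Ct^2|G_\eps|.
\]
Let $X$ be the set of points of $G_t$ at which $\bar p$ is at most twice its mean over $G_t$. Then
$|X|\ge\frac12|G_t|$. Put $X':=\{x\in G:\dist(x,X)<t\}\subset G_{2t}$. Since $-\Delta p\le1$ in $\R^2$, the value
$p(x)$ is at most $t^2/8$ plus the mean of $p$ over $B(x,t)$. Hence
\[
  p\le Ct^2|G_\eps|/|G_t|\qquad\text{on }X'.
\]
The function $g:=-\Delta(\zeta u)$ vanishes outside $G_\eps$, and $u=\int\cG(\cdot,y)g(y)\,dy$ on $X'$. Thus
$|u|^2\le p\int\cG(\cdot,y)|g(y)|^2dy$ on $X'$. Lemma~\ref{lem:brown}\,(ii) and \eqref{cut} now give
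\[
  t^{-2}\int_{X'}|u|^2\le C\|g\|^2\sup_{X'}p
  \le C\,\frac{t^2|G_\eps|}{\eps^2|G_t|}\bigl(\cE_\eps(u)+\|f\|^2\bigr).
\]
By \eqref{cacc} with $\theta=(1-\dist(\cdot,X)/t)_+$ we have
$\int_X|\nabla u|^2\le Ct^{-2}\int_{X'}|u|^2+t^2\|f\|^2$. By \eqref{psi} we have
$\int_X|\psi_u|^2\le t^4\cE_\eps(u)$. These three estimates imply the assertion.
\end{proof}

\subsection{The counting function and traces of resolvent power differences}\label{ssec:main}

We first prove the lower bound for $\xi_\Omega$ when there are no holes.

\begin{thm}\label{thm:lower}
Let $\Omega\subset\R^2$ be a bounded open set whose components are simply connected, and let $1<d<2$.
Assume that, for some $C_0\ge1$,
\[
  |\Omega_r|\le C_0r^{2-d}\quad(r>0),\qquad|\Omega_r|\ge C_0^{-1}r^{2-d}\quad(0<r\le1).
\]
Then there is $c>0$, depending only on $d$ and $C_0$, such that
\[
  N_\Omega(\lambda)\le\frac{|\Omega|}{4\pi}\lambda-c\lambda^{d/2},\qquad\lambda\ge1.
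\]
\end{thm}

\begin{proof}
The constants $C_1,\dots,C_4$ below depend only on $d$ and $C_0$. We use two parameters
$\kappa\in(0,\frac14]$ and $\eps\in(0,1)$, to be fixed in terms of $d$ and $C_0$, and put $t:=\kappa\eps$.

\smallskip\noindent\textit{Step 1.}
Put $\Lambda:=\lambda^{d/2}$ and replace $\Omega$ by $\lambda^{1/2}\Omega$. The two hypotheses then hold with
$\Lambda r^{2-d}$ in place of $r^{2-d}$, and we have to show that $\xi_\Omega(1)\ge c\Lambda$.

For small $\tau>0$ the Riemann mapping theorem provides a smooth set $G\subset\Omega$ that contains
$\Omega\setminus\Omega_\tau$. On $G$ we have $\delta-\tau\le\rho\le\delta$. Hence
$|\Omega_r|-|\Omega_\tau|\le|G_r|\le|\Omega_{r+\tau}|$. If $\tau$ is small enough, then $N_G(1)=N_\Omega(1)$ by the
min-max principle, and
\begin{equation}\label{layers}
  |G_r|\le2C_0\Lambda r^{2-d}\quad(r\ge\eps),\qquad|G_t|\ge(2C_0)^{-1}\Lambda t^{2-d}.
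\end{equation}
As $|G|\le|\Omega|$, it suffices to bound $\xi_G(1)$ from below. Let $\cU$ be the span of the eigenfunctions of
$A_G$ with eigenvalues less than $1$. Since $(1-\nu)^2\le1-\nu$ for $0\le\nu\le1$, we have
\begin{equation}\label{fq}
  \|f\|^2\le-q[u],\qquad u\in\cU.
\end{equation}

\smallskip\noindent\textit{Step 2.}
Put $M:=3+6/(d-1)$ and $R:=\eps^{-1/(d-1)}$, so that $\eps^MR^6=\eps^3$. By Lemma~\ref{lem:obs} and
\eqref{layers} there is a subspace $\cU'\subset\cU$ with
\begin{equation}\label{codim}
  \dim\cU'\ge N_G(1)-C_1\Lambda R^{1-d}=N_G(1)-C_1\Lambda\eps
\end{equation}
on which $\eps^M\cE_1(u)\le C\eps(\cE_\eps(u)+\|f\|^2)$. Insert this into Lemma~\ref{lem:carl}. For all $\eps$
below a threshold that depends only on $d$ we obtain
\[
  \cE_\eps(u)\le C_2\int_Gw|Lu|^2+\|f\|^2,\qquad u\in\cU'.
\]
Moreover, $\int_Gw\le C_3\Lambda\eps^{2-d}$ by \eqref{layers}, because $M>2$.

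Let $X$ be the set from Lemma~\ref{lem:shield}. By \eqref{layers} we have
$t^2|G_\eps|/(\eps^2|G_t|)\le4C_0^2\kappa^d$. Hence
\begin{equation}\label{key}
  \int_X|Lu|^2\le C_4\kappa^d\Bigl(\int_Gw|Lu|^2+\|f\|^2\Bigr),\qquad u\in\cU'.
\end{equation}

\smallskip\noindent\textit{Step 3.}
Assume that $C_4\kappa^d\le1$ and put $\omega:=\frac12(C_4\kappa^dw-\mathbf 1_X)$. Then $|\omega|\le\frac12$. By
\eqref{key} and \eqref{fq},
\[
  q[u]-\int_G\omega|Lu|^2\le q[u]+\tfrac12\|f\|^2\le\tfrac12q[u]<0,\qquad0\ne u\in\cU'.
\]
For $|\omega|\le\frac12$ one has $(1-\omega)^{-1}\le1+\max\{2\omega,\frac23\omega\}$, and therefore
\[
  (1-\omega)^{-1}\le1+C_4\kappa^dw-\tfrac13\mathbf 1_X.
\]
Proposition~\ref{prop:polya}, together with \eqref{codim} and $|X|\ge(4C_0)^{-1}\Lambda t^{2-d}$, yields
\[
  \xi_G(1)\ge\frac{\Lambda\eps^{2-d}}{4\pi}\Bigl(\frac{\kappa^{2-d}}{12C_0}-C_3C_4\kappa^d\Bigr)-C_1\Lambda\eps.
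\]
Since $d>2-d$, we can fix $\kappa$ so small that the bracket is positive. Since $1>2-d$, we can then fix
$\eps$ so small that the right-hand side is a positive multiple of $\Lambda$.
\end{proof}

Finitely many holes can be removed by cuts. Their effect is controlled by the singular values of a
difference of heat semigroups, an idea taken from \cite{HKNSV06}.

\begin{lem}\label{lem:cuts}
Let $\Omega$ be a bounded open set, let $\Gamma$ be a finite union of lines, and put
$\Omega':=\Omega\setminus\Gamma$. Then there is $C$ such that, for large $\lambda$,
\[
  N_{\Omega'}(\lambda)\le N_\Omega(\lambda)\le N_{\Omega'}(\lambda+C)+C\lambda^{1/2}\log^2\lambda.
\]
\end{lem}

\begin{proof}
The first inequality is domain monotonicity. Let $s:=1/\lambda$ and
$\Sigma:=\{x\in\Omega:\dist(x,\Gamma)<s^{1/2}\log\lambda\}$, and extend all semigroups by zero. The operator
\[
  e^{-sA_\Omega}-e^{-sA_{\Omega'}}-e^{-sA_\Sigma}+e^{-sA_{\Sigma\setminus\Gamma}}
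\]
has a non-negative symmetric kernel. It is given by the Brownian paths of duration $s$ that stay in
$\Omega$ and meet both $\Gamma$ and $\Omega\setminus\Sigma$. From any starting point these paths have probability
at most $Ce^{-c\log^2\lambda}\le\lambda^{-1}$. By the Schur test,
$e^{-sA_\Omega}\le e^{-sA_{\Omega'}}+e^{-sA_\Sigma}+\lambda^{-1}$. The number of eigenvalues of $e^{-sA_\Sigma}$ above
$\lambda^{-1}$ is
\[
  N_\Sigma(\lambda\log\lambda)\le C|\Sigma|\lambda\log\lambda\le C\lambda^{1/2}\log^2\lambda.
\]
By the min-max principle, $N_\Omega(\lambda)$ exceeds the number of eigenvalues of $e^{-sA_{\Omega'}}$ above
$e^{-1}-2\lambda^{-1}$ by at most this amount. That number is at most $N_{\Omega'}(\lambda+C)$.
\end{proof}

We can now prove the equivalences \eqref{equiv}. We shall use the heat trace remainder
\begin{equation}\label{z}
  z_\Omega(s):=\int_\Omega\ell_s(x)\,dx=s\int_0^\infty e^{-s\lambda}\xi_\Omega(\lambda)\,d\lambda,
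\end{equation}
for which $(m-1)!\tr R_m(t)=\int_0^\infty s^{m-1}e^{-st}z_\Omega(s)\,ds$.

\begin{thm}\label{thm:main}
Let $\Omega\subset\R^2$ be a bounded open set such that $\R^2\setminus\Omega$ has finitely many components. Let
$1<d<2$ and let $m\ge2$ be an integer. Then the following statements are equivalent.
\begin{itemize}
\item[\rm(i)] $|\Omega_r|\asymp r^{2-d}$ as $r\to0$.
\item[\rm(ii)] $\frac{|\Omega|}{4\pi}\lambda-N_\Omega(\lambda)\asymp\lambda^{d/2}$ as $\lambda\to\infty$.
\item[\rm(iii)] $\tr R_m(t)\asymp t^{d/2-m}$ as $t\to\infty$.
\end{itemize}
\end{thm}

\begin{proof}
Draw a vertical line through each bounded component of $\R^2\setminus\Omega$, let $\Gamma$ be the union of these
lines, and put $\Omega':=\Omega\setminus\Gamma$. The complement of $\Omega'$ is connected, so the components of
$\Omega'$ are simply connected. We have $|\Omega_r|\le|\Omega'_r|\le|\Omega_r|+Cr$. The difference
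$z_{\Omega'}(s)-z_\Omega(s)$ comes from paths that meet $\Gamma$, so it lies between $0$ and $Cs^{-1/2}$, by the
upper bound in Lemma~\ref{lem:brown} and its proof. In view of Lemma~\ref{lem:cuts} and $d>1$, each of the
three statements holds for $\Omega$ if and only if it holds for $\Omega'$. Hence we may assume that
$\Omega=\Omega'$.

(i)$\Rightarrow$(ii) The lower bound is Theorem~\ref{thm:lower}. The upper bound is known
\cite{LF88,L91}, and we recall the argument. There are at most $C\ell^{-d}$ Whitney squares of $\Omega$ with
dyadic side length $\ell$. For $\ell\ge\lambda^{-1/2}$ each of them has at least
$\lambda\ell^2/4\pi-C\lambda^{1/2}\ell$ Dirichlet eigenvalues below $\lambda$. The smaller squares have total area at
most $C\lambda^{d/2-1}$. Summation gives $\xi_\Omega(\lambda)\le C\lambda^{d/2}$.

(ii)$\Rightarrow$(iii) This follows from \eqref{trace}.

(iii)$\Rightarrow$(i) Put $r:=t^{-1/2}$. Lemma~\ref{lem:brown} and the inequality
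$st/2+\delta^2/8s\ge\delta/2r$ give
\[
  c\,|\Omega_r|\le t^{m-1}\tr R_m(t)\le C\int_\Omega e^{-\delta/2r}dx.
\]
The first inequality shows that $|\Omega_r|\le Cr^{2-d}$. With this bound the second one yields
$cr^{2-d}\le|\Omega_{ar}|+Ce^{-a/4}r^{2-d}$ for small $r$ and every $a\ge1$. A large fixed $a$ completes the proof.
\end{proof}

The theorem also determines the order of the spectral shift that a fractal Dirichlet wall causes for the
non-local Robin realizations studied in \cite{BLL13}.

\begin{cor}
Let $\Omega_0\subset\R^2$ be a bounded smooth domain and $B$ a bounded self-adjoint operator in
$L^2(\partial\Omega_0)$. Let $N_{[B]}$ be the counting function of the Laplacian in $\Omega_0$ with the condition
$\partial_\nu u=Bu$. Let $K\subset\Omega_0$ be a compact set with finitely many components whose
$r$-neighbourhood has area $\asymp r^{2-d}$, where $1<d<2$. Then
\[
  N_{[B]}(\lambda)-N_{\Omega_0\setminus K}(\lambda)\asymp\lambda^{d/2},\qquad\lambda\to\infty.
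\]
\end{cor}

\begin{proof}
The function $N_{[B]}$ lies between the counting functions of the Dirichlet problem and of the Robin problem
with the constant coefficient $\|B\|$. By Courant's classical estimate it equals
$|\Omega_0|\lambda/4\pi+O(\lambda^{1/2}\log\lambda)$. Since $|K|=0$, Theorem~\ref{thm:main} applied to
$\Omega_0\setminus K$ gives the claim.
\end{proof}

Finally we consider the triadic Koch snowflake, which satisfies \eqref{mink} with $d=\log4/\log3$.
Its heat asymptotics were studied in \cite{FLV95}, and Step~1 below is a simple form of the scaling
argument used there.

\begin{thm}\label{thm:koch}
Let $\Omega$ be the Koch snowflake domain and $d=\log4/\log3$. There is a $\log9$-periodic function $g$ with
$0<\inf g\le\sup g<\infty$ and at most countably many discontinuities such that
\[
  N_\Omega(\lambda)=\frac{|\Omega|}{4\pi}\lambda-\bigl(g(\log\lambda)+o(1)\bigr)\lambda^{d/2},\qquad\lambda\to\infty,
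\]
provided that $\log\lambda$ stays, modulo $\log9$, in a compact set of continuity points of $g$.
\end{thm}

\begin{proof}
\textit{Step 1.}
Let $s$ be small and $r:=s^{1/2}\log(1/s)$. Up to an error $O(1)$, the first integral in \eqref{z} can be
restricted to $\Omega_r$, and $\ell_s(x)$ can be computed in $\Omega\cap B(x,r)$. The boundary consists of three
congruent Koch arcs, and adjacent arcs leave their common endpoint in disjoint cones. Discard discs of
radius $Cr$ around the endpoints, at a cost $O(\log^2s)$. The rest of the integral splits into three equal
contributions, each determined by one arc and the side of it on which $\Omega$ lies. The boundary also
consists of twelve such arcs scaled by $1/3$. The same procedure at time $s/9$ and radius $r/3$ gives twelve
contributions of the same value. Hence
\[
  z_\Omega(s/9)=4z_\Omega(s)+O(\log^2s),
\]
and $4^{-j}z_\Omega(9^{-j}s)$ converges as $j\to\infty$ for every $s>0$. By \eqref{z} the Laplace transforms of
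the functions $\xi_j(\lambda):=4^{-j}\xi_\Omega(9^j\lambda)$ converge. Note that
$|\xi_j(\lambda)|\le C\lambda^{d/2}$ for all $\lambda>0$.

\smallskip\noindent\textit{Step 2.}
Let $e(\lambda,x)$ be the diagonal of the spectral function of $A_\Omega$. It increases with $\lambda$, and by
\cite{Se78,S01}
\[
  |e(\lambda,x)-\lambda/4\pi|\le C\delta(x)^{-1}\bigl(\lambda^{1/2}+\delta(x)^{-1}\bigr).
\]
Let $\lambda<\lambda'$ lie in a compact subset of $(0,\infty)$, with $\lambda'-\lambda\le1$, and let $a\ge1$. Use
monotonicity on $\{\delta<3^{-j}a\}$ and the displayed estimate on the rest of $\Omega$. With \eqref{mink} this
gives $\xi_j(\lambda')-\xi_j(\lambda)\le Ca^{2-d}(\lambda'-\lambda)+Ca^{1-d}$. For $a=(\lambda'-\lambda)^{-1}$ we obtain
\begin{equation}\label{onesided}
  \xi_j(\lambda')-\xi_j(\lambda)\le C(\lambda'-\lambda)^{d-1}.
\end{equation}

Now argue as in Helly's theorem. Every subsequence of $(\xi_j)$ has a further subsequence that converges on
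the positive rationals. The limit satisfies \eqref{onesided}. It therefore has one-sided limits at every
point, and they agree outside a countable set. Let $\xi_*$ be the function given by the left limits. By
\eqref{onesided} the subsequence converges to $\xi_*$ uniformly on compact sets of continuity points.
By Step~1 the Laplace transform of $\xi_*$ does not depend on the subsequence. Hence the whole sequence
converges, and $\xi_*(9\lambda)=4\xi_*(\lambda)$. The function $g(\log\lambda):=\lambda^{-d/2}\xi_*(\lambda)$ is
$\log9$-periodic and gives the asserted formula. It is bounded away from zero and infinity by
Theorem~\ref{thm:main}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A86} A.~Ancona, On strong barriers and an inequality of Hardy for domains in $\R^n$,
\textit{J. London Math. Soc.} (2) 34 (1986), 274--290.

\bibitem{BLL13} J.~Behrndt, M.~Langer and V.~Lotoreichik, Trace formulae and singular values of resolvent
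power differences of self-adjoint elliptic operators, \textit{J. London Math. Soc.} (2) 88 (2013), 319--337.

\bibitem{vdB94} M.~van den Berg, Heat content and Brownian motion for some regions with a fractal boundary,
\textit{Probab. Theory Related Fields} 100 (1994), 439--456.

\bibitem{Be79} M.\,V.~Berry, Distribution of modes in fractal resonators, in: \textit{Structural Stability in
Physics}, Springer, 1979, 51--53.

\bibitem{B62} M.\,Sh.~Birman, Perturbations of the continuous spectrum of a singular elliptic operator by
varying the boundary and the boundary conditions, \textit{Vestnik Leningrad. Univ.} 17 (1962), 22--55.

\bibitem{BC86} J.~Brossard and R.~Carmona, Can one hear the dimension of a fractal?,
\textit{Comm. Math. Phys.} 104 (1986), 103--122.

\bibitem{FLV95} J.~Fleckinger, M.~Levitin and D.~Vassiliev, Heat equation on the triadic von Koch snowflake:
asymptotic and numerical analysis, \textit{Proc. London Math. Soc.} (3) 71 (1995), 372--396.

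\bibitem{FV93} J.~Fleckinger-Pell\'e and D.~Vassiliev, An example of a two-term asymptotics for the
``counting function'' of a fractal drum, \textit{Trans. Amer. Math. Soc.} 337 (1993), 99--116.

\bibitem{GK70} I.\,C.~Gohberg and M.\,G.~Kre\u{\i}n, \textit{Theory and Applications of Volterra Operators in
Hilbert Space}, Amer. Math. Soc., 1970.

\bibitem{HH73} J.\,W.~Helton and R.\,E.~Howe, Integral operators: commutators, traces, index and homology,
in: Lecture Notes in Math. 345, Springer, 1973, 141--209.

\bibitem{H65} L.~H\"ormander, $L^2$ estimates and existence theorems for the $\bar\partial$ operator,
\textit{Acta Math.} 113 (1965), 89--152.

\bibitem{HKNSV06} D.~Hundertmark, R.~Killip, S.~Nakamura, P.~Stollmann and I.~Veseli\'c, Bounds on the spectral
shift function and the density of states, \textit{Comm. Math. Phys.} 262 (2006), 489--503.

\bibitem{L91} M.\,L.~Lapidus, Fractal drum, inverse spectral problems for elliptic operators and a partial
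resolution of the Weyl--Berry conjecture, \textit{Trans. Amer. Math. Soc.} 325 (1991), 465--529.

\bibitem{L93} M.\,L.~Lapidus, Vibrations of fractal drums, the Riemann hypothesis, waves in fractal media and
the Weyl--Berry conjecture, in: Pitman Res. Notes Math. Ser. 289, Longman, 1993, 126--209.

\bibitem{LF88} M.\,L.~Lapidus and J.~Fleckinger-Pell\'e, Tambour fractal: vers une r\'esolution de la conjecture
de Weyl--Berry pour les valeurs propres du laplacien, \textit{C. R. Acad. Sci. Paris S\'er. I} 306 (1988), 171--175.

\bibitem{LP93} M.\,L.~Lapidus and C.~Pomerance, The Riemann zeta-function and the one-dimensional Weyl--Berry
conjecture for fractal drums, \textit{Proc. London Math. Soc.} (3) 66 (1993), 41--69.

\bibitem{LP96} M.\,L.~Lapidus and C.~Pomerance, Counterexamples to the modified Weyl--Berry conjecture on
fractal drums, \textit{Math. Proc. Cambridge Philos. Soc.} 119 (1996), 167--178.

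\bibitem{LV96} M.~Levitin and D.~Vassiliev, Spectral asymptotics, renewal theorem, and the Berry conjecture for
a class of fractals, \textit{Proc. London Math. Soc.} (3) 72 (1996), 188--214.

\bibitem{LN05} Y.\,Y.~Li and L.~Nirenberg, The distance function to the boundary, Finsler geometry, and the
singular set of viscosity solutions of some Hamilton--Jacobi equations, \textit{Comm. Pure Appl. Math.} 58 (2005), 85--146.

\bibitem{MV97} S.~Molchanov and B.~Vainberg, On spectral asymptotics for domains with fractal boundaries,
\textit{Comm. Math. Phys.} 183 (1997), 85--117.

\bibitem{S01} Yu.~Safarov, Fourier Tauberian theorems and applications, \textit{J. Funct. Anal.} 185 (2001), 111--128.

\bibitem{Se78} R.~Seeley, A sharp asymptotic remainder estimate for the eigenvalues of the Laplacian in a domain
of $\R^3$, \textit{Adv. Math.} 29 (1978), 244--269.

\bibitem{TW26} Q.~Tang and Z.~Wang, Strict Dirichlet P\'olya inequality for simply connected planar domains,
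preprint, arXiv:2610.13139.

\end{thebibliography}

\end{document}
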